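\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\bv}{\mathbf v}

\begin{document}
\title{Coarse and Banach Novikov conjectures for biautomatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every biautomatic group, the coarse assembly map detects every class with non-zero Chern character. We assume nothing about dimension, decay or coarse embeddability. If the group has a finite classifying space, the same argument gives the Banach strong Novikov conjecture for all finite exponents, including $p=2$.
\end{abstract}

\section{Introduction}

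Let $G$ be a finitely generated group and let $1\le p<\infty$. The notation in the two theorems is explained directly after them.

\paragraph{Main Theorem I (arbitrary dimension)}
\emph{Let $G$ be biautomatic. If $\alpha\in KX_*(G)$ has non-zero Chern character in $HX_*(G;\IQ)$, then its image under the $\ell^p$ coarse assembly map has infinite order.}

\emph{The same holds for every connected graph of bounded degree that has a bicombing with finitely many pasts.}

\paragraph{Main Theorem II (finite-dimensional case)}
\emph{Let $G$ have a finite classifying space and an equivariant bicombing with finitely many pasts. Biautomatic groups have such bicombings. Then the assembly map $RK_*(BG)\to K_*(B^p_rG)$ is rationally injective. In particular, this holds for $B^2_rG=C^*_rG$.}

\paragraph{Definitions}
Let $X$ be the vertex set of a connected graph of bounded degree, with its path metric.
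\begin{itemize}
\item The Rips complex $P_r$ consists of the probability measures on $X$ whose support has diameter at most $r$. The groups $KX_*(X)$ and $HX_*(X;\IQ)$ are the colimits over $r$ of its locally finite $K$-homology and rational homology.

\item The algebra $B^p_rG$ is the closure of $\mathbb CG$ in the bounded operators on $\ell^pG$. The assembly maps are recalled in Section~\ref{sec:index}.

\item A \emph{bicombing} is a map $\sigma\colon X\times X\times[0,1]\to X$ with $\sigma(x,z,0)=x$, $\sigma(x,z,1)=z$ and $\sigma(x,x,t)=x$, such that for some $C\ge1$
\begin{equation}\label{eq:comb}
d\big(\sigma(x,z,t),\sigma(x',z',t')\big)\le C\big(d(x,x')+d(z,z')+|t-t'|\,d(x,z)+1\big).
\end{equation}

\item The bicombing has \emph{finitely many pasts} if each $o\in X$ carries a family $\mathcal Q_o$ of at most $C$ non-empty subsets of $X$ with the following property. Whenever $\sigma(x,z,t)=o$, some $Q\in\mathcal Q_o$ satisfies
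\begin{equation}\label{eq:past}
x\in Q\qquad\text{and}\qquad d(z,Q)\ge d(z,o)/C-C.
\end{equation}
Equivariance refers to both $\sigma$ and the families $\mathcal Q_o$.
\end{itemize}

\paragraph{A geometric consequence}
Let $M^n$ be a closed oriented manifold with biautomatic fundamental group $G$. Suppose that the fundamental class of $\widetilde M$ is non-zero in $HX_n(G;\IQ)$. Then zero lies in the spectrum of the Laplacian on $L^2$-forms of $\widetilde M$. Otherwise the signature operator would be invertible and have coarse index zero, although the top component of its Chern character is a non-zero multiple of the fundamental class.

\subsection{Related work}

\paragraph{Cyclic cocycles}
Connes--Moscovici \cite{CM} obtain the strong Novikov conjecture from polynomially bounded cohomology and Property (RD). Engel \cite{E} removes (RD) for polynomially contractible groups, a class containing all automatic groups. The price is the exponent $p=(d+2)/(d+1)$, where $d$ is the top degree of the homology. Ma--Tiwari--Yu \cite{MTY} replace (RD) by subexponential decay in their work on the Baum--Connes conjecture. We use no estimate for convolution operators.

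\paragraph{Combings and embeddings}
The coarse Baum--Connes conjecture holds for bounded geometry spaces that embed coarsely into Hilbert space \cite{Yu} and for proper coarsely convex spaces \cite{FO}. Property A was recently proved for $\mathrm{CAT}(0)$ groups \cite{Had}. The work closest to ours is that of Engel--Wulff \cite{EW}, who study coarse assembly for coherent and expanding combings. Expansion and convexity both force nearby combing lines to approach each other towards their origin. An automatic structure provides no evident substitute for this, and we use the finiteness of its set of states instead.

Some hypothesis is needed: rational injectivity fails in general for both the coarse and the reduced assembly map \cite{O1,O2}.

\paragraph{Sources of the methods}
Detecting indices by families of almost constant $K$-theory classes goes back to Gromov--Lawson \cite{GL} and Connes--Gromov--Moscovici \cite{CGM}; see also \cite{KY} and \cite[Chapter~11]{WY}. The parameter manifold in the proof of Main Theorem II is used in the same way in \cite{MWXYZ}. Section~\ref{sec:part} combines the median halving of Roth--Roughgarden \cite{RR} with region growing as in \cite{B} and the rounding of Kleinberg--Tardos \cite{KT}.

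\subsection{Related open questions and problems}

Our results fall short of the case $p=2$ for all automatic groups. The following points remain unresolved.
\begin{enumerate}
\item Can ``biautomatic'' be weakened to ``automatic''? Condition \eqref{eq:past} still holds, but our simplices need the dependence on $x$ in \eqref{eq:comb}.
\item Can the finite classifying space be dropped from Main Theorem II? We do not know whether a biautomatic group can have infinite rational cohomological dimension. Main Theorem I holds whatever the answer is.
\item Main Theorem I says nothing about classes with vanishing Chern character. Is coarse assembly injective on them?
\end{enumerate}

\subsection{Idea of the proof of the main theorems}

A coarse cohomology class measures linking with a base point. To pair it with an index, we map a ball of radius $R$ to a Euclidean space with very small Lipschitz constant, and extend the class to a neighbourhood of fixed width of the image. The map may identify distant points. So we must span simplices on such points without meeting the base point.

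By \eqref{eq:past}, the line from $x$ to $z$ avoids a distant ball if $x$ and $z$ have nearly the same distance to each past of each point of that ball. We iterate this observation to span simplices (Section~\ref{sec:comb}). Each step requires control of $\exp(R^{1-\theta})$ Lipschitz functions on a set with $\exp(O(R))$ points. This is just within reach of a random partition that rarely separates neighbours (Section~\ref{sec:part}). The partitions supply both the Euclidean map and the vertices of the simplices (Section~\ref{sec:euc}).

\section{Random partitions of finite subsets of $\ell^\infty$}\label{sec:part}

In this section $\lesssim$ hides only universal constants.

\begin{lem}\label{lem:part}
Let $V$ be a set with $N$ elements, let $f_1,\dots,f_d\colon V\to\IR$, and let $S>0$. There is a random partition of $V$ such that every $f_i$ oscillates by at most $S$ on every piece, and
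\[
\Pr(x,z\text{ lie in different pieces})\lesssim
\log\log(16d)\,\sqrt{\log(2d)\log(2dN)}\;\frac{\max_i|f_i(x)-f_i(z)|}{S}.
\]
\end{lem}

\begin{proof}
Put $\kappa_j=2^j\log2$, and let $n$ be minimal with $e^{\kappa_n}\ge2d$. Then $\kappa_n\le2\log(2d)$ and $n+1\lesssim\log\log(16d)$. Set
\[
\Delta=S/(2n+2),\qquad h=\max_i|f_i(x)-f_i(z)|/\Delta .
\]
The assertion is trivial for pairs with $12\kappa_nh>1$, so we only estimate the other pairs.

For every non-empty $W\subset V$ we construct a finite set $\Omega$ and non-negative unit vectors $\xi_x\in\ell^2\Omega$, for $x\in W$. The $f_i$ will oscillate by at most $S$ on each set $\{x:\xi_x(\omega)>0\}$, and
\begin{equation}\label{eq:hell}
1-\langle\xi_x,\xi_z\rangle\le A\kappa_nh^2\log|W|
\end{equation}
will hold with a universal $A$. We use induction on $|W|$, the case $|W|=1$ being trivial.

\emph{The covering of $W$.}
Subtract from each $f_i$ a median on $W$ and adjoin the negatives. This gives $2d$ functions $f$, each positive on at most half of $W$. Let $j\le n$ be maximal such that every set $\{f>j\Delta\}$ has at most $e^{-\kappa_j}|W|$ elements. Write $\kappa=\kappa_j$.

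If $j=n$, let $I$ consist of all $2d$ functions. If $j<n$, let $I$ consist of one function with $|\{f>(j+1)\Delta\}|>e^{-2\kappa}|W|$. In both cases $|I|\le e^\kappa$. For $f\in I$ let $u_f$ be the truncation of $f/\Delta-j$ to $[0,1]$. Put
\[
u=\max_{f\in I}u_f,\qquad W_f=\{u_f>0\},\qquad W_0=\{u<1\}.
\]

\emph{A partition of unity.}
Define $c\colon W\to\IR^{\{0\}\sqcup I}$ by
\[
c_0=\min(1,2-2u),\qquad c_f=e^{-2\kappa}(e^{6\kappa u_f}-1).
\]
If $u(x)\ge\frac12-h$, then some $c_f(x)$ is at least $e^{\kappa-1/2}-e^{-2\kappa}>\frac12$. Otherwise $c_0(x)=c_0(z)=1$. Hence $\|c(x)\|\ge\frac12$, and
\[
|c_0(x)-c_0(z)|^2\le16h^2\sum_{f\in I}c_f(x)^2,\qquad
|c_f(x)-c_f(z)|\le12\kappa h\big(c_f(x)+e^{-2\kappa}\big).
\]
Let $\psi=c/\|c\|$ and $q=\sum_{f\in I}\psi_f(x)^2$. The coordinate $\psi_i$ is supported in $W_i$, and
\begin{equation}\label{eq:cost}
\|\psi(x)-\psi(z)\|^2\lesssim\kappa^2h^2(q+e^{-3\kappa})
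\le\kappa_nh^2(\kappa q+e^{-2\kappa}).
\end{equation}

\emph{The induction step.}
On each non-empty $W_i$ take the vectors $\xi^i_x$ given by induction, and put $L_i=\log|W_i|$. There is one exception. If $j=n$, all functions already oscillate by at most $S$ on $W_0$. We then use a constant vector on $W_0$ and put $L_0=0$.

In every case $L_f\le\log|W|-\kappa$ and $L_0\le\log|W|-e^{-2\kappa}$. Therefore
\[
\sum_i\psi_i(x)\psi_i(z)L_i
\le\tfrac12\sum_i\big(\psi_i(x)^2+\psi_i(z)^2\big)L_i
\le\log|W|-\tfrac14(\kappa q+e^{-2\kappa}).
\]
The vectors $\xi_x=\bigoplus_i\psi_i(x)\xi^i_x$ satisfy
\[
1-\langle\xi_x,\xi_z\rangle\le\tfrac12\|\psi(x)-\psi(z)\|^2+A\kappa_nh^2\sum_i\psi_i(x)\psi_i(z)L_i .
\]
Together with \eqref{eq:cost}, this proves \eqref{eq:hell} if $A$ is large enough.

\emph{Rounding.}
Take $W=V$. Draw independent uniform points $(\omega_1,t_1),(\omega_2,t_2),\dots$ of $\Omega\times[0,1]$. Label $x$ by the first $\omega_l$ with $t_l<\xi_x(\omega_l)^2$, and partition $V$ by labels. The labels of $x$ and $z$ differ with probability at most $\|\xi_x^2-\xi_z^2\|_1\le2\|\xi_x-\xi_z\|_2$. Now apply \eqref{eq:hell}.
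\end{proof}

\section{Bicombings and their simplices}\label{sec:comb}

\subsection{Biautomatic groups}

\begin{lem}\label{lem:bi}
A biautomatic group has an equivariant bicombing with finitely many pasts.
\end{lem}

\begin{proof}
We may take a biautomatic language with exactly one word for each element. Its words are uniform quasi-geodesics \cite[Theorems~2.5.1 and~3.3.4]{Ep}. For $x\ne z$, let $w$ be the word for $x^{-1}z$. Define $\sigma(x,z,t)$ as $x$ times the prefix of $w$ of length $\lfloor t|w|\rfloor$. Put $\sigma(x,x,t)=x$.

Moving either endpoint by one edge changes the path by a bounded amount at every time. The length also changes by a bounded amount: once the shorter path has ended, the longer one is a quasi-geodesic inside a bounded set. This gives \eqref{eq:comb}.

Fix a deterministic automaton for the language. For each reachable state $s$ put
\[
Q(o,s)=\{o\bar u^{-1}: u\text{ leads from the initial state to }s\},
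\]
where $\bar u$ is the element represented by $u$. Suppose that $\sigma(x,z,t)=o$ with $x\neq z$. Split $w=uv$ at $o$, and let $s$ be the state after $u$. Then $x\in Q(o,s)$. For any $x'=o\bar u'^{-1}\in Q(o,s)$, the word $u'v$ is accepted and labels a path from $x'$ to $z$. Hence
\[
d(x',z)\ge|v|/C-C\ge d(o,z)/C-C.
\]
If $x=z$, take the initial state.
\end{proof}

\subsection{Simplices that avoid a ball}

From now on $X$ has a bicombing with finitely many pasts. Fix $k\ge1$. Let $R$ be a large integer and $I_R=\{0,1/R,\dots,1\}$.

Let $a=(a_0,\dots,a_m)$ be a tuple in $X$ with $m\le k$ and diameter at most $12R$. For $s\in I_R^m$ define maps $\varphi_j\colon X\to X$ by
\begin{equation}\label{eq:phi}
\varphi_0(z)=z,\qquad\varphi_{j+1}(z)=\sigma\big(\varphi_j(a_j),\varphi_j(z),s_j\big).
\end{equation}
The map $\varphi_j$ is $(2C)^j$-Lipschitz. It depends only on $a_0,\dots,a_{j-1}$ and $s_0,\dots,s_{j-1}$. Put $F_a(s)=\varphi_m(a_m)$.

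Suppose every coordinate of $s$ changes by at most $1/R$, and let $e_j$ be the largest resulting displacement of a point $\varphi_j(a_l)$. By \eqref{eq:comb},
\[
e_0=0,\qquad e_{j+1}\le C\big(2e_j+12(2C)^j+1\big).
\]
So multi-affine interpolation on the grid extends $F_a$ to a map $[0,1]^m\to P_{r_1}$, where $r_1$ depends only on $C$ and $k$.

Setting $s_j=1$ omits $a_j$. Setting $s_j=0$ makes $\varphi_{j+1}$ constant, and the result is $F_{(a_0,\dots,a_j)}$, whatever the later coordinates are. Hence $F_a$ factors through the simplex $\Delta^m$ with barycentric coordinates
\[
t_j=s_0\cdots s_{j-1}(1-s_j)\quad(j<m),\qquad t_m=s_0\cdots s_{m-1}.
\]
The resulting maps $F_a\colon\Delta^m\to P_{r_1}$ are compatible with passing to faces. By \eqref{eq:comb}, the distance from $a_0$ to the points in the support of $F_a$ is bounded in terms of $C$, $k$ and the diameter of $a$.

We use the radii
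\begin{equation}\label{eq:radii}
\rho_j=R^{1-\theta_j},\qquad\theta_j=3^{\,j-k-1}\qquad(0\le j\le k).
\end{equation}

\begin{lem}\label{lem:avoid}
Let $R$ be large and $b\in X$. Suppose that $d(a_l,b)>\rho_0$ for all $l$. Suppose also that
\begin{equation}\label{eq:similar}
\big|d(\varphi_j(a_j),Q)-d(\varphi_j(a_l),Q)\big|\le\rho_j/(4C)
\end{equation}
for all $j<l$, all $s\in I_R^j$, all $o\in B(b,\rho_{j+1})$ and all $Q\in\mathcal Q_o$. Then $F_a$ is supported outside $B(b,\rho_k)$.
\end{lem}

\begin{proof}
We show by induction on $j$ that $d(\varphi_j(a_l),b)>\rho_j$ for $l\ge j$. Suppose that $o=\varphi_{j+1}(a_l)$ lies in $B(b,\rho_{j+1})$ for some $l>j$. By \eqref{eq:past}, some $Q\in\mathcal Q_o$ contains $\varphi_j(a_j)$ and satisfies
\[
d(\varphi_j(a_l),Q)\ge(\rho_j-\rho_{j+1})/C-C.
\]
For large $R$ this contradicts \eqref{eq:similar}.
\end{proof}

\section{Euclidean neighbourhoods of Rips complexes}\label{sec:euc}

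We treat both main theorems at once. Either $\Gamma$ is trivial, or $\Gamma=G$ is torsion-free, $X$ is its Cayley graph and the bicombing is equivariant.

Let $Y$ be a finite simplicial complex with a principal $\Gamma$-covering $\tY$. Write $\lambda_v(y)$ for the barycentric coordinates of $y\in\tY$. Choose base points $b(v)\in X$ equivariantly for the vertices $v$ of $\tY$. Base points of adjacent vertices are a bounded distance apart. Put
\[
Z_r=(\tY\times P_r)/\Gamma,\qquad D(y,\mu)=\sum_{v,x}\lambda_v(y)\mu(x)\,d(b(v),x).
\]
The function $D$ is proper on $Z_r$. For even $N$, let $\beta_N\in K^0_c(\IR^N)$ be the Bott class.

\begin{prop}\label{prop:slow}
For every $r\ge1$ there is $r'\ge r$ with the following property. Let $\xi\in K^1_c(Z_{r'})$ and $\varepsilon>0$. Then there are an integer $m\ne0$, an even $N$, and a continuous unitary matrix function $W$ on $Z_r\times\IR^N$, equal to $1$ outside a compact set, such that
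\begin{enumerate}
\item $[W]=m\,\xi|_{Z_r}\times\beta_N$;
\item $\|W(y,\mu,t)-W(y,\mu',t)\|\le\varepsilon$ whenever $\mu$ and $\mu'$ lie in a common simplex.
\end{enumerate}
\end{prop}

The proof occupies this section. Set $k=(\dim Y+1)(\dim P_r+1)$, so that $\dim Z_r<k$. Constants may depend on all these data, but not on $R$, which will tend to infinity.

\subsection{Random apexes}

For $0\le j<k$ and points $b,a_0,\dots,a_{j-1}$ of $X$, let $\mathcal F(b;a_0,\dots,a_{j-1})$ consist of $d(-,b)$ and the functions
\[
z\mapsto d(\varphi_j(z),Q),\qquad s\in I_R^j,\quad o\in B(b,2\rho_{j+1}),\quad Q\in\mathcal Q_o.
\]
These are $\exp(O(\rho_{j+1}))$ functions, each $(2C)^j$-Lipschitz. The ball $B(b,5R)$ has $\exp(O(R))$ points. Apply Lemma~\ref{lem:part} to this ball with $S=\rho_j/(8C)$. Two points at distance at most $r$ are then separated with probability
\begin{equation}\label{eq:small}
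O\big(\log R\cdot\sqrt{\rho_{j+1}R}\,/\rho_j\big)=O\big(R^{-\theta_j/2}\log R\big).
\end{equation}

A \emph{frame} is a tuple $\bv=(v_0,\dots,v_k)$ of vertices of a common simplex of $\tY$. Repetitions are allowed. For each non-empty $T\subset\{0,\dots,k\}$ put $b_T=b(v_{\min T})$, and take an independent uniform \emph{seed} $\omega_T\in[0,1]$. Let $x$ lie within $4R$ of one of the points $b(v_i)$. We define \emph{apexes} $a_T(x)\in B(b_T,5R)$ by induction on $|T|$.

Suppose that points $a_{T'}$ are given for all non-empty $T'\subsetneq T$. For every chain
\[
T_0\subsetneq\dots\subsetneq T_{j-1}\subsetneq T,\qquad0\le j<k,
\]
take the random partition of $B(b_T,5R)$ just constructed for $\mathcal F(b_T;a_{T_0},\dots,a_{T_{j-1}})$. Form the common refinement of these partitions and realise it as a function of $\omega_T$. Mark one point in each piece. Make these choices equivariantly, and so that they depend on $\bv$ only through the $v_i$ with $i\in T$. Now use the points $a_{T'}=a_{T'}(x)$, and let $a_T(x)$ be the marked point of the piece containing $x$.

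Write $A^\bv(x)=(a_T(x))_T$. On $B(b(v),4R)$ define
\[
\delta_v(x,z)=\sum_{\text{frames }\bv\ni v}\Pr\big(A^\bv(x)\ne A^\bv(z)\big).
\]
If the two arrays differ, there is a minimal $T$ at which they do. At that $T$ both points use the same partition, and its seed is independent of the seeds of the proper subsets of $T$. The numbers of sets, chains and frames involved are bounded. So \eqref{eq:small} gives
\begin{equation}\label{eq:delta}
\sup_{v,\ d(x,z)\le r}\delta_v(x,z)\longrightarrow0\qquad(R\to\infty).
\end{equation}

Each summand of $\delta_v(x,z)$ is half the squared $L^2$-distance between the random basis vectors indexed by $A^\bv(x)$ and $A^\bv(z)$. Since the ball is finite, there are maps $\Phi_v\colon B(b(v),4R)\to\IR^{N_0}$ with
\begin{equation}\label{eq:Phi}
\|\Phi_v(x)-\Phi_v(z)\|^2=\delta_v(x,z),\qquad\Phi_{\gamma v}(\gamma x)=\Phi_v(x)\quad(\gamma\in\Gamma).
\end{equation}

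\subsection{A coherent choice of apexes}

Let $\eta>0$. Define a simplicial complex $L$ whose vertices are the pairs $(v,x)$ with $d(b(v),x)\le7R/2$. A set of vertices is a simplex if their first entries lie in a simplex of $\tY$ and
\[
\delta_v(x,x')\le\eta\quad\text{for any two of its vertices }(v,x),(v',x').
\]
We call the second entries the \emph{points} of the simplex. The group $\Gamma$ acts freely on the simplices, with finitely many orbits. Choose equivariantly a vertex $(v(\tau),x(\tau))$ in each simplex $\tau$.

A \emph{flag} is a non-empty chain $J$ of simplices of the skeleton $L^{(k)}$. Let $\type J\subset\{0,\dots,k\}$ be the set of their dimensions. A frame \emph{fits} $J$ if $v_{\dim\tau}=v(\tau)$ for all $\tau\in J$. Every flag has a fitting frame.

Suppose each flag $J$ has been assigned a number $\omega_J\in[0,1]$. For a point $x$ of $\min J$, compute $a_{\type J}(x)$ using a fitting frame and the seeds $\omega_{\type J'}=\omega_{J'}$ for $J'\subset J$. Denote the result by $a_J(x)$. It does not depend on the frame.

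\begin{lem}\label{lem:coherent}
There is $\eta>0$, independent of $R$, for which the numbers $\omega_J$ can be chosen $\Gamma$-invariantly so that $a_J(x)$ is the same for all points $x$ of $\min J$.
\end{lem}

\begin{proof}
Let $B$ bound the number of pairs $(J,\bv)$ with a prescribed largest simplex of $J$ and with $\bv$ fitting $J$. It depends only on $k$ and $Y$. Put
\[
\eta=(k+1)^{-1}(2B)^{-k-2},\qquad\eta_n=(2B)^{n-k-1}\quad(-1\le n\le k).
\]
For a flag $J$ with $\dim\max J=n$, let $T(J)=\type J\cup\{n+1,\dots,k\}$. Fix the seeds of the subsets of $\type J$ as above, and leave the others random. Let $q(J,\bv)$ be the probability that the array $(a_T(x))_{T\subset T(J)}$ is not constant on the points $x$ of $\min J$. By induction on $n$ we arrange that
\begin{equation}\label{eq:q}
q(J,\bv)\le\eta_n\quad\text{for every frame $\bv$ fitting $J$.}
\end{equation}

Take one $n$-simplex $\tau$ from each orbit. Choose the $\omega_J$ with $\max J=\tau$ independently and uniformly. We bound the expectation of $q(J,\bv)$ in two cases.
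\begin{itemize}
\item If $J=\{\tau\}$, compare each point of $\tau$ with $x(\tau)$. The definition of $L$ gives the bound $(k+1)\eta=\eta_{-1}$.
\item Otherwise let $J^-=J\setminus\{\tau\}$. Then $\min J^-=\min J$ and $T(J)\subset T(J^-)$. The newly chosen seeds are among those left random in $q(J^-,\bv)$. So the expectation is at most $q(J^-,\bv)\le\eta_{n-1}$.
\end{itemize}
By Markov's inequality, all the inequalities \eqref{eq:q} with $\max J=\tau$ hold simultaneously with probability at least $1/2$. Fix such a choice and transport it along the orbit.

Finally, whether $a_J(x)$ is constant on $\min J$ depends only on seeds that have been fixed. If it were not constant, we would have $q(J,\bv)=1>\eta_n$.
\end{proof}

Fix this $\eta$ and these seeds, and write $a_J$ for the common value. If $J'\subset J$, then $\min J\subset\min J'$. So the apexes used in constructing $a_J$ are exactly the points $a_{J'}$.

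Let $L_\infty\subset L$ be the full subcomplex on the vertices with $d(b(v),x)\ge R$. Let $L_0\subset L$ consist of the simplices whose points have diameter at most $r$. For large $R$, \eqref{eq:delta} shows that the condition on $\delta_v$ is automatic for such sets. We have $\dim L_0<k$, and taking marginals gives a projection $\pi\colon L_0\to\tY\times P_r$.

\begin{lem}\label{lem:retract}
There is $r'\ge r$, independent of $R$, such that for large $R$ there is an equivariant map of pairs
\[
F\colon\big(L^{(k)},L_\infty^{(k)}\big)\to\big(\tY\times P_{r'},\{D\ge\rho_k/2\}\big).
\]
Its restriction to $(L_0,L_0\cap L_\infty)$ is equivariantly homotopic to $\pi$ as a map of pairs.
\end{lem}

\begin{proof}
The first component of $F$ is the projection to $\tY$. The simplices of the second barycentric subdivision of $L^{(k)}$ are the chains of flags $J_0\subsetneq\dots\subsetneq J_m$. On such a simplex, define the second component to be $F_a$ with $a=(a_{J_0},\dots,a_{J_m})$. The tuple has diameter at most $12R$, and these maps agree on common faces.

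Suppose that the flags lie in a simplex $\tau$ of $L_\infty$, and put $b=b(v(\tau))$. We check the hypotheses of Lemma~\ref{lem:avoid}. Each partition controls the distance to its base point to within $\rho_0/(8C)$. Hence $d(a_{J_l},b)>\rho_0$ for large $R$.

Let $j<l$, and let $x$ be a point of $\min J_l$. Then $x$ is also a point of $\min J_j$. The partitions defining $a_{J_j}$ and $a_{J_l}$ both involve the chain
\[
\type J_0\subsetneq\dots\subsetneq\type J_{j-1}.
\]
The balls of radius $2\rho_{j+1}$ about their base points contain $B(b,\rho_{j+1})$. So each function in \eqref{eq:similar} differs at either apex by at most $\rho_j/(8C)$ from its value at $x$. This proves \eqref{eq:similar}, and $F$ is a map of pairs.

On $L_0$ put $x_J=x(\min J)$. Triangulate the prism over each subdivided simplex in the standard way, and use the maps $F_a$ for
\[
a=(a_{J_0},\dots,a_{J_i},x_{J_i},\dots,x_{J_m}).
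\]
These simplices have dimension $m+1\le k$. Condition \eqref{eq:similar} holds at the positions $j\le i$ by the argument just given. At later positions it compares two points at distance at most $r$, so the difference is at most $(2C)^kr$. Hence Lemma~\ref{lem:avoid} applies over $L_0\cap L_\infty$, and we obtain a homotopy of pairs.

This homotopy ends in a map at bounded distance from $\pi$. A straight-line homotopy finishes the proof, with $r'$ depending only on $C$, $k$ and $r$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slow}}

\emph{The Euclidean map.}
Define
\[
\Psi(y,\mu)=\Big(D(y,\mu)/R,\ \big(\lambda_v(y)\textstyle\sum_x\mu(x)\Phi_v(x)\big)_v\Big)\in\IR^N
\]
wherever the right-hand side makes sense. There is one block for each vertex of $Y$, and $v$ denotes its unique lift with $\lambda_v(y)>0$. If there is no such lift, the block is zero. We add a zero coordinate if necessary to make $N$ even. The map $\Psi$ is continuous and $\Gamma$-invariant. By \eqref{eq:delta} and \eqref{eq:Phi}, the oscillation of $\Psi(y,-)$ on simplices of $P_r$ tends to zero uniformly as $R\to\infty$.

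Put $c=1/(2\dim Y+2)$. Fix $0<\epsilon_0\le1/8$ with $(4\epsilon_0/c)^2\le\eta$. Inside $\tY\times P_r$ let
\[
E=\{D\le3R\},\qquad E_\infty=\{2R\le D\le3R\}.
\]
Writing $t_0$ for the first coordinate of $t\in\IR^N$, set
\begin{align*}
U&=\{(y,t):\|t-\Psi(y,\mu)\|\le\epsilon_0\text{ for some }(y,\mu)\in E\},\\
U_\infty&=U\cap\{t_0\ge3/2\}.
\end{align*}
All four sets are compact modulo $\Gamma$. The formula $\overline\Psi(y,\mu)=(y,\Psi(y,\mu))$ defines a map $(E,E_\infty)\to(U,U_\infty)$.

\emph{Comparison with $L$.}
For large $R$, the open sets
\[
O_{v,x}=\{(y,t):\lambda_v(y)>c,\ \|t-\Psi(y,x)\|<2\epsilon_0\},
\]
indexed by the vertices of $L$, cover $U$. If $O_{v,x}$ meets $O_{v',x'}$, then $\delta_v(x,x')\le(4\epsilon_0/c)^2\le\eta$. If $O_{v,x}$ meets $U_\infty$, then $d(b(v),x)\ge R$. An equivariant partition of unity therefore gives a map
\[
\nu\colon(U,U_\infty)\to(L,L_\infty).
\]

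Let $\lambda'(y)$ be the probability vector proportional to $(\max(\lambda_v(y)-c,0))_v$. Put $\iota(y,\mu)=\lambda'(y)\otimes\mu\in L_0$. For every vertex $(v,x)$ in the support of $\iota(y,\mu)$, the set $O_{v,x}$ contains $\overline\Psi(y,\mu)$. So $\iota$ and $\nu\overline\Psi$ are homotopic maps $(E,E_\infty)\to(L,L_\infty)$, along straight lines. Likewise $\pi\iota$ is homotopic to the inclusion. By Lemma~\ref{lem:retract}, $F\iota$ is homotopic to the inclusion
\[
(E,E_\infty)\to\big(\tY\times P_{r'},\{D\ge\rho_k/2\}\big).
\]

\emph{Extending the class.}
All these maps and homotopies are equivariant. We divide by $\Gamma$ without changing the notation.

For large $R$, the class $\xi$ is represented by a unitary equal to $1$ on $\{D\ge\rho_k/2\}$. The components of $\ch F^*\xi$ of degree less than $k$ extend from the $k$-skeleton to $(L,L_\infty)$. Pull them back by $\nu$ to a class $\zeta$ in the rational \v Cech cohomology of $(U,U_\infty)$. Since $\dim E<k$, the homotopies above give
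\[
\overline\Psi{}^*\zeta=\ch\big(\xi|_{(E,E_\infty)}\big).
\]
The Chern character is a rational isomorphism for compact pairs. Hence there is a unitary matrix function $w$ on $U$, equal to $1$ on $U_\infty$, with $\overline\Psi{}^*[w]=m\,\xi|_{(E,E_\infty)}$ for some $m\ne0$. We have no control over the variation of $w$, and we need none.

\emph{The almost constant unitary.}
Let $\operatorname{cl}$ be self-adjoint Clifford multiplication on the spinors of $\IR^N$, with grading $\epsilon$. Put $e_0=(1-\epsilon)/2$ and
\[
e(t)=\tfrac12\Big(1+\cos(\pi\|t\|)\,\epsilon+\sin(\pi\|t\|)\operatorname{cl}(t)/\|t\|\Big)\quad(\|t\|\le1),
\]
extended by $e_0$ outside the unit ball. With a suitable choice of grading, $[e]-[e_0]=\beta_N$. The Lipschitz constant of $e$ in operator norm does not depend on $N$.

Write $e=e\big((t-\Psi(y,\mu))/\epsilon_0\big)$ and $w=w(y,t)$. For $(y,\mu)\in E$ and $(y,t)\in U$ define
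\[
W(y,\mu,t)=\big(e\otimes w+(1-e)\otimes1\big)\big(e_0\otimes w^*+(1-e_0)\otimes1\big).
\]
This equals $1$ if $\|t-\Psi(y,\mu)\|\ge\epsilon_0$ or $D(y,\mu)\ge2R$. So it extends continuously by $1$ to $Z_r\times\IR^N$.

Only $e$ depends on $\mu$, and $\epsilon_0$ is independent of $R$. This gives property~2 for large $R$. For property~1, substitute $t=\Psi(y,\mu)+t'$, and deform $w$ through
\[
w\big(y,\Psi(y,\mu)+st'\big),\qquad0\le s\le1,\quad\|t'\|\le\epsilon_0.
\]
At $s=0$ we obtain the standard representative of $\overline\Psi{}^*[w]\times\beta_N$.\qed

\section{Index pairings and the main theorems}\label{sec:index}

Decompose $P_r$ equivariantly into uniformly bounded Borel sets indexed by $X$. This identifies an ample module over $C_0(P_r)$ with $\ell^2(X;H)$. Since $X$ has bounded degree, bounded operators of finite propagation also act on $\ell^p(X;H)$.

Let $B^p$ be the closure, on this space, of the $\Gamma$-invariant locally compact operators of finite propagation. A class $\alpha\in K_*^\Gamma(P_r)$ is represented by an invariant operator $T$ of finite propagation. Its index is the image $\mu_p(\alpha)\in K_*(B^p)$ under assembly. For trivial $\Gamma$ this is the $\ell^p$ coarse assembly map, and $B^2$ is the Roe algebra \cite{HR}. For $\Gamma=G$, the algebra $B^p$ is an inductive limit of matrix algebras over $B^p_rG$, and we obtain the map of Main Theorem II.

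Twisting $T$ along the fibres by $\xi\in K^*_c(Z_r\times\IR^N)$ gives a family index
\[
\xi/\alpha\in K^*_c(Y\times\IR^N).
\]
This slant product is natural in $r$ and commutes with multiplication by $\beta_N$. The next lemma is the family version of the pairing with almost constant bundles.

\begin{lem}\label{lem:pair}
Let $W_n$ be unitary matrix functions on $Z_r\times\IR^{N_n}$, equal to $1$ outside compact sets. Suppose that they satisfy property~2 of Proposition~\ref{prop:slow} with $\varepsilon_n\to0$. If $\mu_p(\alpha)=0$, then $[W_n]/\alpha=0$ for all large $n$.
\end{lem}

\begin{proof}
Let $l_n$ be the matrix size of $W_n$. Let $\mathcal D$ be the $C^*$-algebra of bounded sequences $f_n\in C_0(Z_r\times\IR^{N_n},M_{l_n})$ whose oscillation on simplices of $P_r$ tends to zero uniformly. The $W_n$ define a class $[W]\in K_1(\mathcal D)$.

Let $\mathcal K_n^p$ be the closure of the finitely supported matrices with compact entries, acting on $\ell^p(X;H\otimes\mathbb C^{l_n})$. Let $J_n^p$ be the algebra of equivariant continuous maps $\tY\times\IR^{N_n}\to\mathcal K^p_n$ that vanish at infinity modulo $\Gamma$.

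The algebra $B^p$ acts on $\ell^p(X;H\otimes\mathbb C^{l_n})$ with a bound independent of $n$, by the Marcinkiewicz--Zygmund inequality. For $a\in B^p$ and $f\in\mathcal D$ we have $af_n\in J^p_n$ and $\|[a,f_n]\|\to0$. For $a$ of finite propagation this follows from local compactness and bounded degree, and the general case follows by approximation. Multiplication therefore induces a pairing
\[
K_*(B^p)\times K_1(\mathcal D)\to K_{*+1}\Big(\prod J^p_n\Big/\bigoplus J^p_n\Big)
\to\prod K_{*+1}(J^p_n)\Big/\bigoplus K_{*+1}(J^p_n).
\]

First let $p=2$. Morita equivalence gives $K_*(J^2_n)\cong K^*_c(Y\times\IR^{N_n})$. The operator $T$ also commutes asymptotically with $\mathcal D$, and $\mu_2(\alpha)$ is the boundary of the class of $T$ modulo $B^2$. Boundary maps are compatible with products. So the pairing sends $(\mu_2(\alpha),[W])$ to the sequence of indices of $T$ twisted by $W_n$. Up to a common sign, this is $([W_n]/\alpha)_n$.

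For general $p$, repeat the construction with the maximum of the operator norms on $\ell^p$ and $\ell^2$. The index of $T$ exists in this completion and maps to both $\mu_p(\alpha)$ and $\mu_2(\alpha)$. The corresponding algebra $J_n$ maps to $J^p_n$ and to $J^2_n$. Both maps are $K$-theory isomorphisms on fibres, because each fibre is an inductive limit of the same matrix algebras. They are therefore $K$-theory isomorphisms, by Mayer--Vietoris over $Y$. Naturality of the pairing now proves the lemma.
\end{proof}

\begin{prop}\label{prop:main}
For every $Y$ and $r\ge1$ there is $r'\ge r$ with the following property. If $\alpha\in K^\Gamma_*(P_r)$ and $\mu_p(\alpha)$ is torsion, then $\xi|_{Z_r}/\alpha\in K^*(Y)$ is torsion for every $\xi\in K^*_c(Z_{r'})$.
\end{prop}

\begin{proof}
After replacing $\alpha$ by a multiple, we have $\mu_p(\alpha)=0$. For odd $\xi$, apply Proposition~\ref{prop:slow} with $\varepsilon=1/n$. Lemma~\ref{lem:pair} and Bott periodicity give $m_n\,\xi|_{Z_r}/\alpha=0$ for large $n$, where $m_n\ne0$. For even $\xi$, replace $Y$ by $Y\times S^1$ and multiply $\xi$ by the generator of $K^1(S^1)$.
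\end{proof}

\begin{proof}[Proof of Main Theorem I]
By Lemma~\ref{lem:bi}, it suffices to treat a graph $X$ that has a bicombing with finitely many pasts. Represent $\alpha$ on some $P_r$, and suppose that $\mu_p(\alpha)$ is torsion. Apply Proposition~\ref{prop:main} with $\Gamma$ trivial and $Y$ a point. The image of $\alpha$ then pairs to zero with all of $K^*_c(P_{r'})$.

The Chern character identifies $K^*_c(P_{r'})\otimes\IQ$ with $H^*_c(P_{r'};\IQ)$. The dual of the latter is the locally finite rational homology of $P_{r'}$. Hence $\ch\alpha$ vanishes there, and so also in $HX_*(X;\IQ)$.
\end{proof}

\begin{proof}[Proof of Main Theorem II]
Embed a finite simplicial model of $BG$ in an even-dimensional Euclidean space, and let $Y$ be the double of a smooth regular neighbourhood. This is a closed, stably parallelisable manifold. It comes with an inclusion $i\colon BG\to Y$ and a retraction $Y\to BG$. Let $\tY$ be the pull-back of $EG$, and put $\Gamma=G$.

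For large $r$ there is an equivariant map $EG\to P_r$. Take $r'$ from Proposition~\ref{prop:main}. The group is torsion-free, so there is also an equivariant map $P_{r'}\to EG\subset\tY$. The composite $EG\to EG$ is equivariantly homotopic to the identity.

Let $\xi\in K^0_c(Z_{r'})$ be the pull-back of the Thom class of the diagonal in $(\tY\times\tY)/G$. For $\alpha\in K_*(BG)$, the slant product $\xi/\alpha$ is the Poincar\'e dual of $i_*\alpha$. If $\mu_p(\alpha)$ is torsion, Proposition~\ref{prop:main} shows that $i_*\alpha$ is torsion. Since $i$ has a left inverse, so is $\alpha$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{B} Y.~Bartal, \emph{Graph decomposition lemmas and their role in metric embedding methods}, ESA 2004.
\bibitem{CGM} A.~Connes, M.~Gromov and H.~Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom.\ Funct.\ Anal.\ 3 (1993).
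\bibitem{CM} A.~Connes and H.~Moscovici, \emph{Cyclic cohomology, the Novikov conjecture and hyperbolic groups}, Topology 29 (1990).
\bibitem{E} A.~Engel, \emph{Banach strong Novikov conjecture for polynomially contractible groups}, arXiv:1702.02269.
\bibitem{EW} A.~Engel and C.~Wulff, \emph{Coronas for properly combable spaces}, J.\ Topol.\ Anal.\ 15 (2023).
\bibitem{Ep} D.~B.~A.~Epstein et al., \emph{Word Processing in Groups}, Jones and Bartlett, 1992.
\bibitem{FO} T.~Fukaya and S.~Oguni, \emph{A coarse Cartan--Hadamard theorem with application to the coarse Baum--Connes conjecture}, J.\ Topol.\ Anal.\ 12 (2020).
\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ.\ Math.\ IH\'ES 58 (1983).
\bibitem{HR} N.~Higson and J.~Roe, \emph{Analytic $K$-Homology}, Oxford University Press, 2000.
\bibitem{KY} G.~Kasparov and G.~Yu, \emph{The coarse geometric Novikov conjecture and uniform convexity}, Adv.\ Math.\ 206 (2006).
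\bibitem{KT} J.~Kleinberg and \'E.~Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships}, J.\ ACM 49 (2002).
\bibitem{Had} \emph{Linear isoperimetric inequalities in cocompact Hadamard spaces}, arXiv:2612.22848.
\bibitem{MTY} Q.~Ma, S.~Tiwari and G.~Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.
\bibitem{MWXYZ} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu and B.~Zhu, \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.
\bibitem{O1} OpenAI, \emph{A counterexample to the coarse Novikov conjecture}, preprint, 2026.
\bibitem{O2} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, 2026.
\bibitem{RR} A.~Roth and T.~Roughgarden, \emph{Interactive privacy via the median mechanism}, STOC 2010.
\bibitem{WY} R.~Willett and G.~Yu, \emph{Higher Index Theory}, Cambridge University Press, 2020.
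\bibitem{Yu} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent.\ Math.\ 139 (2000).
\end{thebibliography}
\end{document}
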